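\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{A positive density form of Berend's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for a totally irreducible hyperbolic action of $\ZZ^r$ by automorphisms of a torus, with $r\ge7$, every infinite orbit visits every non-empty open set with a lower frequency that is bounded below independently of the orbit. We also show that invariant measures cannot concentrate near an invariant subgroup that they do not charge. In particular, limits of long periodic orbits have no atoms. No assumption on entropy is made. The proof rests on a variant of the subspace theorem with polynomial dependence on the dimension.
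\end{abstract}

\maketitle

\section{Introduction}

Furstenberg \cite{Fu} proved that the numbers $2^m3^nx$ are dense modulo one for every irrational $x$. Berend \cite{Be} found the corresponding theorem for commuting automorphisms of a torus $\TT^N=\RR^N/\ZZ^N$. Much less is known about how these orbits are distributed. The invariant measures are understood only under a hypothesis of positive entropy (see \cite{KS,EL}), and the effective results in \cite{BLMV,Wa} measure how fast an orbit becomes dense, without giving a positive proportion of visits. Two basic questions arise.

\begin{enumerate}
\item[(A)] Can a limit of longer and longer periodic orbits have an atom?
\item[(B)] Does every infinite orbit spend a positive proportion of its time in every non-empty open set?
\end{enumerate}

For multiplication by $2$ and $3$ on the circle, (A) is asked by Downarowicz and Huczek \cite{DH}. Non-concentration for endomorphisms of the circle is the subject of the recent preprint \cite{NC}, which is the closest work known to us. Nothing from it is used below. For unipotent flows, concentration near smaller orbits is excluded by the work of Dani and Margulis \cite{DM} and of Mozes and Shah \cite{MS}. For the diagonal group on the space of lattices such concentration does occur, as Solan and Yifrach \cite{SY} have shown.

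In this paper we answer both questions for groups of toral automorphisms of rank at least seven. The answer to (A) is no and the answer to (B) is yes. This covers the action of the units of any totally real field of degree at least eight.

Question (A) contains a question about greatest common divisors. Let $A_1,\dots,A_r$ be the commuting matrices, and suppose that the entries of all the $A_i^m-I$ have a common divisor $q\ge e^{\eta m}$. Then a proportion of the orbit of $(1/q,0,\dots,0)$, bounded below in terms of $\eta$, lies within $q^{-1/2}$ of the origin. Common divisors of this size were excluded for large $m$ by means of the subspace theorem, first by Bugeaud, Corvaja and Zannier \cite{BCZ} for powers of integers and then in \cite{CRZ,CZ} for matrices and $S$-units. We extend their idea to close approaches to the origin which need not recur periodically, and whose depths may be spread over arbitrarily many scales.

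\section{Results and notations}

Let $\Gamma$ be a commutative subgroup of $\mathrm{GL}_N(\ZZ)$. Its \emph{eigencharacters} are the homomorphisms $\chi:\Gamma\to\CC^*$ on the diagonal of a simultaneous triangularization. Our hypothesis is the following.

\begin{enumerate}
\item[(H)] For every eigencharacter $\chi$, the group $\chi(\Gamma)$ has rank at least $7$ and is not contained in the unit circle.
\end{enumerate}

It passes to subgroups of finite index, to invariant subtori and to quotients.

\begin{theorem}\label{main}
Let $\Gamma$ satisfy \textup{(H)}.
\begin{enumerate}
\item[(i)] Let $Y\subset\TT^N$ be a closed invariant subgroup. For every $\varepsilon>0$ there is $\delta>0$ such that
\[
\mu\{x: 0<\dist(x,Y)<\delta\}<\varepsilon
\]
for every $\Gamma$-invariant Borel probability measure $\mu$ on $\TT^N$.
\item[(ii)] Suppose that $\Gamma$ is free abelian with basis $A_1,\dots,A_r$ and contains an element all of whose positive powers have irreducible characteristic polynomial. For every non-empty open $V\subset\TT^N$ there is $c(V)>0$ such that every non-torsion point $x$ satisfies
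\[
\liminf_{L\to\infty}\frac{\#\{a\in\ZZ^r\cap[-L,L]^r: A_1^{a_1}\cdots A_r^{a_r}x\in V\}}{(2L)^r}\ge c(V).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}\label{periodic}
Let $\Gamma$ satisfy \textup{(H)}. Let $(x_k)$ be a sequence of torsion points with only finitely many terms in each proper closed subgroup of $\TT^N$. Then every weak limit of the uniform measures on the orbits $\Gamma x_k$ vanishes on all translates of proper subtori. In particular it has no atoms.
\end{corollary}

\begin{corollary}\label{gap}
Let $K$ be a number field of unit rank at least $7$. There is $c>0$ with the following property. Let $\mathfrak a$ be a non-zero ideal, let $G$ be the image of $\Oc_K^*$ in $\Oc_K/\mathfrak a$, and let $\psi$ be an additive character of $\Oc_K/\mathfrak a$ that is not constant on $G$. Then
\[
\Bigl|\sum_{u\in G}\psi(u)\Bigr|\le(1-c)\,\#G.
\]
\end{corollary}

We comment on the hypotheses. Some condition on the rank is needed. A single hyperbolic automorphism has infinite orbits that are not dense, and long periodic orbits that converge to the point mass at $0$. The second half of (H) is needed too. If $\chi(\Gamma)$ is an infinite subgroup of the unit circle, then $\Gamma$ acts by rotations on a plane, and arbitrarily small circles around $0$ carry invariant measures. Moreover, (ii) cannot be improved to equidistribution, since the image of a real eigenvector spends half of its time in any neighbourhood of $0$.

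The number $7$ comes from the method. We expect the theorem to hold from rank two on, but we do not prove it for ranks two to six. Nor do we prove that the limits in Corollary \ref{periodic} equal Haar measure. The proof bounds the number of certain exceptional scales and not their size, so it does not make $\delta$ or $c(V)$ effective.

Besides textbook tools we use two published results. The first is Evertse's form of Roth's lemma, of which we state a special case. Here $h$ is the absolute logarithmic Weil height and $|F|_1$ is the sum of the absolute values of the coefficients of $F$.

\begin{proposition}[Theorem 3 in \cite{Ev}]\label{roth}
Let $k\ge2$. Let $F\ne0$ be an integer polynomial in $k$ pairs of variables, homogeneous of degree $D_i\ge1$ in the $i$-th pair. Let $\xi_1,\dots,\xi_k$ be algebraic numbers. Suppose that $D_i/D_{i+1}\ge2k^3$ for $i<k$, and that
\[
D_i\,h(\xi_i)>(3k^3)^k\,(D_1+\dots+D_k+\log|F|_1)\qquad(1\le i\le k).
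\]
Then the index of $F$ at $((1:\xi_1),\dots,(1:\xi_k))$ with respect to $(D_1,\dots,D_k)$ is less than $1$.
\end{proposition}

The second is a special case of Berend's theorem.

\begin{proposition}[\cite{Be}]\label{berend}
Under the assumptions of Theorem \ref{main}\textup{(ii)}, the only infinite closed invariant subset of $\TT^N$ is $\TT^N$.
\end{proposition}

The plan of the proof is as follows. The times $a$ at which an orbit is near $0$ lie in disjoint convex regions of $\RR^r$, one for each good approximation to the starting point. If many regions of size $s$ lie close together, then the differences of the approximations give a short vector in a lattice of some dimension $n$. We show that this can happen for only $O(n^5\log n)$ dyadic values of $s$. At every other scale the regions have density $O(n^{1-9r/10})$. For $r\ge7$ the densities are therefore summable over all scales, uniformly in the orbit.

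We now fix notation. Let $K$ be a number field of degree $d$ with ring of integers $\Oc$, and let $\sigma$ run over its $d$ embeddings into $\CC$. Put $K_\RR=K\otimes\RR$ and $X=K_\RR/\Oc$. For $x\in X$ let $\|x\|$ be the least value of $\max_\sigma|\sigma z|$ over the lifts $z$ of $x$.

Let $u_1,\dots,u_r$, with $r\ge7$, be multiplicatively independent units. Write $u^a=\prod u_i^{a_i}$ for $a\in\ZZ^r$, and
\[
\ell_\sigma(a)=\sum_i a_i\log|\sigma u_i|\qquad(a\in\RR^r).
\]
We assume that no $\ell_\sigma$ vanishes identically. We have $\sum_\sigma\ell_\sigma=0$, and $a\mapsto(\ell_\sigma(a))_\sigma$ is injective by the unit theorem. The constants implied by $O$ and $\ll$ depend only on $K$ and the $u_i$. A \emph{scale} is one of the numbers $1,2,4,8,\dots$

\section{Proof of the main theorem}

\subsection*{Exceptional scales}
Let $n\ge2$, let $y_1,\dots,y_n$ be the coordinates on $K^n$, and put $y_0=0$. For $0\le j\le n$ the forms $y_i-y_j$ with $0\le i\le n$, $i\ne j$, are a basis $\Bc_j$ of the integral linear forms. An \emph{$(n,s)$-norm} on $K_\RR^n$ is a norm
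\[
y\longmapsto\max_\sigma\ \max_{f\in\Bc_{j(\sigma)}}e^{w_{\sigma,f}}|f(\sigma y)|,\qquad |w_{\sigma,f}|\le ns,
\]
where conjugate embeddings have the same $j(\sigma)$ and the same weights.

Let $e^{\lambda_1}\le\dots\le e^{\lambda_n}$ be its successive minima on $\Oc^n$, with linear independence taken over $K$. Let $g_1,\dots,g_n$ be independent vectors attaining them, and let $T_p$ be the $K$-span of $g_1,\dots,g_p$. Then
\begin{equation}\label{mink}
-ns-\log2\le\lambda_j\le ns,\qquad d\sum_j\lambda_j\le\sum_{\sigma,f}w_{\sigma,f}+O(n).
\end{equation}
The first bounds are immediate. The last is Minkowski's second theorem for the $\ZZ$-lattice $\Oc^n$, because $d(j-1)+1$ vectors that are independent over $\QQ$ span a $K$-space of dimension at least $j$.

A subspace of $K^n$ is \emph{$s$-low} if it has a basis in $\Oc^n$ such that all conjugates of all coordinates have modulus at most $e^s$. A scale $s$ is \emph{$n$-exceptional} if $s<n$, or if for some $(n,s)$-norm and some $1\le p<n$
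\[
\lambda_{p+1}-\lambda_p\ge\frac{s}{8dn}\quad\text{and $T_p$ is not $s$-low.}
\]

\begin{lemma}\label{scales}
The number of $n$-exceptional scales is $O(n^5\log n)$.
\end{lemma}

This is a relative of the interval result of Evertse and Ferretti \cite{EF}, and the auxiliary polynomial is of the kind used by Roth, by Schmidt, and by Faltings and W\"ustholz \cite{FW}. We need the bound to be polynomial in $n$ and the weights to be free to change with $s$. To achieve this we reduce to two variables by taking leading forms, and we avoid exterior powers.

\begin{proof}
Put $k=(192d)^2(d+1)n^5$ and let $C$ be a large constant. If the number of exceptional scales exceeds a suitable multiple of $k\log n$, we can choose exceptional scales $s_1,\dots,s_k$ with
\begin{equation}\label{sep}
s_1\ge n^{Ck},\qquad s_{i+1}\ge n^Cs_i.
\end{equation}
Each comes with a norm and an index $p$ as in the definition. We derive a contradiction.

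\emph{Step 1: a pair of coordinates at each scale.} Consider one of these scales $s$. After permuting the coordinates, the annihilator $T_p^\perp$ has a basis
\[
y_l-\sum_{j\le p}\xi_{jl}\,y_j\qquad(p<l\le n).
\]
If all $\xi_{jl}$ had height at most $s/(dn)$, then clearing denominators in the corresponding echelon basis of $T_p$ would show that $T_p$ is $s$-low. After a further permutation we may therefore assume that $\xi=\xi_{p,p+1}$ satisfies
\begin{equation}\label{xi}
h(\xi)>s/(dn).
\end{equation}

We put two filtrations on the linear forms. Let $t_1,\dots,t_n$ be the basis dual to $g_1,\dots,g_n$. The \emph{level} of a non-zero form is the least $\lambda_j$ such that $t_j$ occurs in it. The forms of level at least $\lambda_{p+1}$ are those in $T_p^\perp$. Next give $y_j$ the \emph{grade} $j$, except that $y_{p+1}$ has grade $p$. The \emph{leading form} of a polynomial is its part of highest total grade.

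Any two filtrations of a finite-dimensional vector space have a common adapted basis. Hence there is a basis $t'_1,\dots,t'_n$, with $t'_j$ of level $\lambda_j$, which is adapted to the levels and whose leading forms are independent. These leading forms are multiples of the $y_j$ with $j\ne p,p+1$, together with two forms in $y_p,y_{p+1}$.

The leading form of an element of $T_p^\perp$ is a multiple of one of
\[
y_{p+1}-\xi y_p,\quad y_{p+2},\ \dots,\ y_n.
\]
So these are, up to constants, the leading forms of $t'_{p+1},\dots,t'_n$. Thus $y_{p+1}-\xi y_p$ belongs to a basis element of some level $\lambda''\ge\lambda_{p+1}$. The other form in $y_p,y_{p+1}$ belongs to one of some level $\lambda'\le\lambda_p$.

Put $\theta=\lambda''-\lambda'$ and $m_p=m_{p+1}=\lambda'$. For every other $j$, let $m_j$ be the level of the basis element whose leading form is a multiple of $y_j$. Then
\begin{equation}\label{theta}
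\frac{s}{8dn}\le\theta\le3ns,\qquad\sum_jm_j=\sum_j\lambda_j-\theta.
\end{equation}

\emph{Step 2: the auxiliary polynomial.} From now on a subscript $i$ refers to the scale $s_i$, and a bar denotes the mean of $n$ numbers. Let $H\ge ns_k$ be a power of two. Put
\[
D_i=H/s_i,\qquad D=\sum_iD_i\le 2H/s_1.
\]
We consider polynomials in $k$ blocks of $n$ variables that are homogeneous of degree $D_i$ in block $i$.

Give the variables of block $i$ real weights of modulus at most $2ns_i$, with mean $\bar c_i$ and variance $v_i$. The weight of a uniformly chosen monomial then has mean $\sum_iD_i\bar c_i$ and variance
\[
\sum_i\frac{D_i(D_i+n)}{n+1}\,v_i\le8knH^2.
\]
Put $E=4H\sqrt{(d+1)kn}$. By Chebyshev's inequality, the weight differs from its mean by more than $E$ for at most a fraction $1/(2d+2)$ of the monomials.

Let $\Lambda=\sum_iD_i\bar\lambda_i$ and $\Theta=\sum_iD_i\theta_i/n$. We ask for a polynomial $P$ with the following properties.
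\begin{enumerate}
\item[(a)] For each $\sigma$, when $P$ is written in the bases $\Bc_{j_i(\sigma)}$, all its monomials have $w_\sigma$-weight at least $\sum_iD_i\bar w_{i,\sigma}-E$.
\item[(b)] When $P$ is written in the coordinates $y$, all its monomials have $m$-weight at most $\Lambda-\Theta+E$.
\end{enumerate}
By \eqref{theta} the mean $m$-weight is $\Lambda-\Theta$. So the number of linear equations is at most half the number of unknowns. There are at most $n^D$ unknowns, and the equations have integer coefficients of modulus at most $2^D$. Siegel's lemma gives a non-zero integer polynomial $P$ satisfying (a) and (b), with coefficients of modulus at most $(2n)^D$.

\emph{Step 3: the product formula.} Write $P$ in the variables $t$ by substituting $y=\sum_jt_jg_j$ in every block. The level of a monomial is the sum of the levels of its factors. The coefficient $z$ of a monomial of level $\Lambda'$ lies in $\Oc$. Since $|f(\sigma g_j)|\le e^{\lambda_j-w_{\sigma,f}}$, property (a) gives
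\[
\log|\sigma z|\le\Lambda'-\sum_iD_i\bar w_{i,\sigma}+E+O(D\log n).
\]
If $z\ne0$, we sum over $\sigma$ and use \eqref{mink} and \eqref{sep}. This gives
\begin{equation}\label{level}
\Lambda'\ge\Lambda-E-O(D\log n)\ge\Lambda-2E.
\end{equation}
Each $t_j$ is a combination of forms $t'_l$ of level at least $\lambda_j$. So \eqref{level} also holds for the monomials of $P$ in the variables $t'$.

\emph{Step 4: Roth's lemma.} The leading form of $P$ is obtained by keeping its $t'$-monomials of highest grade and replacing each $t'_j$ by its leading form. View it as a polynomial in the variables other than the $k$ distinguished pairs $(y_p,y_{p+1})$, and let $F$ be one of its non-zero coefficients. Then $F$ is homogeneous in each pair, and its coefficients are among those of $P$. The corresponding monomials of $P$ all have the same $m$-weight $W$, and $W\le\Lambda-\Theta+E$ by (b).

Now write $F$ in the two leading forms belonging to each pair. Suppose that a monomial occurs in which the form $y_{p+1}-\xi y_p$ of block $i$ has exponent $\beta_i$. It comes from a $t'$-monomial of level $W+\sum_i\theta_i\beta_i$. By \eqref{level},
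\[
\sum_i\theta_i\beta_i\ge\Theta-3E.
\]
By \eqref{theta} and the choice of $k$ we have $\Theta\ge kH/(8dn^2)\ge6E$ and $\theta_i\le3nH/D_i$. Therefore
\[
\sum_i\frac{\beta_i}{D_i}\ge\frac{k}{48dn^3}\ge1.
\]
Multiply $F$ by powers of the variables $y_p$ so that its degrees become $D_1,\dots,D_k$. It then has index at least $1$ at $((1:\xi_1),\dots,(1:\xi_k))$. On the other hand $D_ih(\xi_i)>H/(dn)$ by \eqref{xi}, while $D+\log|F|_1\ll H(\log n)/s_1$. For large $C$, condition \eqref{sep} gives both hypotheses of Proposition \ref{roth}. This is the desired contradiction.
\end{proof}

\subsection*{Counting approximations}
Fix $x\in K_\RR$. For $\rho\in\Oc$ we define its \emph{region} and its \emph{size} by
\begin{align*}
\Delta_\rho&=\{a\in\RR^r: e^{\ell_\sigma(a)}|\sigma(x-\rho)|\le1/3\text{ for all }\sigma\},\\
s(\rho)&=-\sum_\sigma\log|\sigma(x-\rho)|.
\end{align*}
The size may be infinite. The regions are closed and convex. They are pairwise disjoint, because a non-zero integer of $K$ has norm at least $1$ in absolute value. For $a\in\Delta_\rho$ the numbers
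\begin{equation}\label{slack}
-\log|\sigma(x-\rho)|-\ell_\sigma(a)
\end{equation}
are positive and have sum $s(\rho)$. Hence $\Delta_\rho$ has diameter $O(s(\rho))$. If $a\in\ZZ^r$ and $\|u^ax\|<\delta\le1/3$, then $a$ lies in a region of size greater than $\log(1/\delta)$.

\begin{lemma}\label{count}
There is a power of two $n_0$ with the following property. If $n\ge n_0$ and the scale $s$ is not $n$-exceptional, then for every $x$, each cube of side $n^{9/10}s$ meets at most $n$ regions of size at least $s$.
\end{lemma}

\begin{proof}
Put $M=n^{9/10}$ and note that $s\ge n$. Suppose that the cube meets the regions of distinct $\rho_0,\dots,\rho_n$, all of size at least $s$. Multiplying $x$ and the $\rho_j$ by some $u^a$, we may assume that the cube is within $O(1)$ of the origin.

For each $j$ choose $a$ in the intersection of $\Delta_{\rho_j}$ with the cube. Decrease the numbers \eqref{slack} to non-negative numbers with sum $s$, and add $\ell_\sigma(a)$ back. This gives vectors $w_j=(w_{j\sigma})_\sigma$, with equal entries at conjugate embeddings, such that
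\[
|\sigma(x-\rho_j)|\le e^{-w_{j\sigma}},\qquad\sum_\sigma w_{j\sigma}=s,\qquad|w_{j\sigma}|\ll Ms.
\]
For $i\ne j$, taking the norm of $\rho_i-\rho_j$ gives $\sum_\sigma\min(w_{i\sigma},w_{j\sigma})\le d\log2$. Thus, in the $\ell^1$-norm,
\begin{equation}\label{apart}
s\le\|w_i-w_j\|_1\ll Ms.
\end{equation}

For each $\sigma$ choose $j(\sigma)$ with $w_{j(\sigma)\sigma}$ maximal, and give the form $y_i-y_{j(\sigma)}$ the weight $w_{i\sigma}$. For large $n$ this defines an $(n,s)$-norm. The vector $y^*=(\rho_i-\rho_0)_{i=1}^n$ has norm at most $2$.

There are only $n$ minima, so there is $\tau\in[1,s/(2d)]$ such that no $\lambda_j$ lies in $(\tau,\tau+s/(8dn)]$. Call a vector of $\Oc^n$ \emph{short} if its norm is at most $e^\tau$, and let $T$ be the span of the short vectors. Then $y^*\in T$. The space $T$ is $s$-low, since $s$ is not exceptional. Short vectors satisfy
\begin{equation}\label{short}
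|\sigma(y_i-y_j)|\le2\exp\bigl(\tau-\min(w_{i\sigma},w_{j\sigma})\bigr)\qquad(0\le i,j\le n).
\end{equation}
We prove incompatible upper and lower bounds for $p=\dim T$.

\emph{The upper bound.} Choose $p$ short vectors and $p$ coordinates with non-zero determinant $z\in\Oc$. Let $I$ consist of these $p$ indices and $0$. Up to sign, $z$ can be computed from the differences $y_i-y_j$, $i\in I\setminus\{j\}$, for any $j\in I$. For each $\sigma$ take the $j\in I$ with the largest $w_{j\sigma}$. Then \eqref{short} gives
\[
0\le\sum_\sigma\log|\sigma z|\le dp\log(2p)+dp\tau-(p+1)s+O(Ms).
\]
Here $d\tau\le s/2$, and $d\log(2p)\le s/4$ for large $n$. Hence
\begin{equation}\label{upper}
p\ll n^{9/10}.
\end{equation}

\emph{The lower bound.} For each $j$ let $w_{j'}$ be a nearest neighbour of $w_j$. By \eqref{apart} there is $\kappa\ge s$ such that $\kappa\le\|w_j-w_{j'}\|_1<2\kappa$ for $\gg n/\log n$ indices $j$. These $w_j$ are $\kappa$-separated. For any constant $Q$ we can therefore select a set $J$ of $\gg_Q n/\log n$ of these indices for which the $w_j$ are $Q\kappa$-separated.

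For $j\in J$ let $\varphi_j$ be the restriction of $y_j-y_{j'}$ to $T$. It is non-zero because $\varphi_j(y^*)\ne0$. Put $c_{j\sigma}=w_{j\sigma}-s/d$, so that $\sum_\sigma c_{j\sigma}=0$. By \eqref{short},
\begin{equation}\label{phi}
|\sigma\varphi_j(y)|\le e^{3\kappa-c_{j\sigma}}\qquad\text{for short }y.
\end{equation}
Ranks and bases of subsets of $J$ will refer to the forms $\varphi_j$.

We claim that if $A\subset J$ has rank $q$, and $B_\sigma$ is a basis of $A$ for each $\sigma$, then
\begin{equation}\label{bases}
\frac1q\sum_\sigma\sum_{j\in B_\sigma}c_{j\sigma}\le C_1\kappa,
\end{equation}
where $C_1$ depends only on $d$. Choose $q$ short vectors on which the forms of $A$ have rank $q$. For a basis $B$ of $A$, let $z_B\in\Oc\setminus\{0\}$ be the determinant of the values of the $\varphi_j$, $j\in B$, at these vectors. Define $z'_B$ in the same way with $q$ suitable vectors from a basis that shows $T$ to be $s$-low.

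The quotient $z_B/z'_B$ does not depend on $B$. All conjugates of $z'_B$ have modulus at most $q!(2e^s)^q\le e^{2qs}$, and hence at least $e^{-2dqs}$. So for a fixed basis $B$, by \eqref{phi},
\[
\log|\sigma z_B|\le\log|\sigma z_{B_\sigma}|+2(d+1)qs\le(2d+6)q\kappa-\sum_{j\in B_\sigma}c_{j\sigma}.
\]
Summing over $\sigma$ proves \eqref{bases}.

Now choose a non-empty $A\subset J$ that maximizes $(\#A)^{19/20}/\rk A$, and put $q=\rk A$. Let $\omega_\sigma(t)$ be the proportion of $j\in A$ with $c_{j\sigma}>t$. By maximality these $j$ form a set of rank at least $q\,\omega_\sigma(t)^{19/20}$. Choose $B_\sigma$ greedily, in decreasing order of $c_{j\sigma}$. For every $t$ it then contains a basis of that set. Using $\omega^{19/20}-\omega\ge\omega(1-\omega)/20$ on $[0,1]$, we get
\begin{align*}
\frac1q\sum_{j\in B_\sigma}c_{j\sigma}-\frac1{\#A}\sum_{j\in A}c_{j\sigma}
&\ge\frac1{20}\int_\RR\omega_\sigma(t)(1-\omega_\sigma(t))\,dt\\
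&=\frac1{40(\#A)^2}\sum_{i,j\in A}|c_{i\sigma}-c_{j\sigma}|.
\end{align*}
Sum over $\sigma$. The means over $A$ add up to zero. If $\#A\ge2$, it follows that the left side of \eqref{bases} is at least $Q\kappa/80$. We fix $Q>80C_1$ and conclude that $\#A=1$.

The maximal ratio is therefore $1$, and
\[
p\ge\rk J\ge(\#J)^{19/20}\gg(n/\log n)^{19/20}.
\]
For large $n$ this contradicts \eqref{upper}.
\end{proof}

\subsection*{Summing over the scales}
For a scale $s$, let $n(s)$ be the least power of two $n\ge n_0$ for which $s$ is $n$-exceptional. Put $\alpha=9r/10-1$. Since $r\ge7$ we have $\alpha>5$, so Lemma \ref{scales} gives
\[
\sum_sn(s)^{-\alpha}\ll\sum_{n=2,4,8,\dots}n^{5-\alpha}\log n<\infty.
\]
Consequently
\[
\Phi(\delta)=\sum_{2s>\log(1/\delta)}n(s)^{-\alpha}
\]
tends to $0$ with $\delta$. This function does not depend on $x$. Write $B_L=[-L,L]^r$.

\begin{lemma}\label{small}
Let $\delta\le1/3$ and let $S\le L$ be a scale. The proportion of the points $a\in B_L\cap\ZZ^r$ that satisfy $\|u^ax\|<\delta$ and lie in a region of size less than $S$ is
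\[
\ll\Phi(\delta)+(S/L)^{r-10/9}.
\]
\end{lemma}

\begin{proof}
Let $s<S$ be a scale. Let $n$ be the largest power of two with $n<n(s)$ and $n^{9/10}s\le L$. We claim that the regions with size in $[s,2s)$ contain a proportion $O(n^{-\alpha})$ of the lattice points of $B_L$.

This is trivial if $n<n_0$. Otherwise cover $B_L$ by $O((L/(n^{9/10}s))^r)$ cubes of side $n^{9/10}s$. By Lemma \ref{count} each cube meets at most $n$ of these regions, and each region contains $O(s^r)$ lattice points. This proves the claim.

By the choice of $n$ we have $n^{-\alpha}\ll n(s)^{-\alpha}+(s/L)^{r-10/9}$. It remains to sum over the scales $s<S$ with $2s>\log(1/\delta)$.
\end{proof}

\begin{lemma}\label{measure}
Every probability measure $\mu$ on $X$ that is invariant under $u_1,\dots,u_r$ satisfies $\mu\{x:0<\|x\|<\delta\}\ll\Phi(\delta)$ for $\delta\le1/3$.
\end{lemma}

\begin{proof}
A point $x$ with $\|x\|<\delta$ has a unique lift $z$ with all $|\sigma z|<\delta$. Put $s(x)=-\sum_\sigma\log|\sigma z|$. For any $x$, if $\|u^ax\|<\delta$, then $s(u^ax)$ is the size of the region containing $a$. Integrate Lemma \ref{small} with respect to $\mu$, let $L\to\infty$, and then let $S\to\infty$. This gives
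\[
\mu\{x:\|x\|<\delta,\ s(x)<\infty\}\ll\Phi(\delta).
\]

A point with $s(x)=\infty$ lies in the image of $Z_\sigma=\{z\in K_\RR:\sigma z=0\}$ for some $\sigma$. The map $Z_\sigma\to X$ is injective and equivariant. So the restriction of $\mu$ to its image lifts to a finite invariant measure on $Z_\sigma$. For each embedding $\sigma'$, some $u_i$ multiplies $|\sigma'z|$ by a constant different from $1$. A finite invariant measure is therefore carried by $\{\sigma'z=0\}$. As this holds for all $\sigma'$, the lifted measure is carried by $\{0\}$.
\end{proof}

\begin{lemma}\label{point}
There are $\delta_0,c_0>0$ such that for every $x\in X\setminus\{0\}$ and all $L\ge L_0(x)$, the proportion of $a\in B_L\cap\ZZ^r$ with $\|u^ax\|<\delta_0$ is at most $1-c_0$.
\end{lemma}

\begin{proof}
Lift $x$ to $K_\RR$. Fix a large $n\ge n_0$ and put $\eta=n^{-9/10}$. Let $S$ be the least scale with $S\ge2\eta L$. For large $L$ it is not $n$-exceptional, by Lemma \ref{scales}. By Lemma \ref{count}, at most $n$ regions $\Delta_{\rho_j}$ of size at least $S$ meet $B_L$. Put $R_j=\Delta_{\rho_j}\cap B_L$.

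A region that does not contain the origin lies on one side of a hyperplane through the origin. At most one region contains the origin. Since $x\notin\Oc$, that region lies in a fixed half-space $\{\ell_\sigma\le\mathrm{const}\}$. So for large $L$ every $R_j$ has volume at most $\frac23\vol B_L$. Put
\[
R'_j=(1-\eta)R_j+\eta B_L\subset B_L.
\]
The Brunn--Minkowski inequality gives $\vol R'_j\ge(1+c\eta)\vol R_j$, where $c=(3/2)^{1/r}-1$.

If $i\ne j$ and $a\in R'_i\cap R'_j$, then $a$ is within $O(\eta L)$ of both regions. Thus all the numbers $\ell_\sigma(a)+\log|\sigma(\rho_i-\rho_j)|$ are bounded above by $O(\eta L)$. Their sum is non-negative, so they are $O(\eta L)$ in absolute value. Hence $R'_i\cap R'_j$ has diameter $O(\eta L)$, and
\[
(1+c\eta)\sum_j\vol R_j\le\sum_j\vol R'_j\le\bigl(1+O(n^2\eta^r)\bigr)\vol B_L.
\]

Each $R_j$ contains $\vol R_j+O(L^{r-1})$ lattice points. Lemma \ref{small} accounts for the remaining regions. So the proportion of $a$ with $\|u^ax\|<\delta$ is at most
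\[
\frac1{1+c\eta}+O\bigl(\eta^{r-20/9}+\Phi(\delta)+n/L\bigr).
\]
Since $r-20/9>1$, the lemma follows by fixing first $n$ large and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
An irreducible quotient of the $\Gamma$-module $\QQ^N$ is a number field $K$, on which $\Gamma$ acts through a group of units. The embeddings of $K$ give eigencharacters. After rescaling so that $\ZZ^N$ maps into $\Oc$, we obtain an equivariant surjective homomorphism $\pi:\TT^N\to X$. By (H), a maximal independent system in this group of units satisfies our standing assumptions.

(i) Passing to $\TT^N/Y$, we may assume that $Y=0$. We use induction on $N$, the case $N=0$ being trivial. For small $\delta$, a point $x$ with $0<\dist(x,0)<\delta$ either satisfies $0<\|\pi x\|\ll\delta$ or lies in the identity component of $\ker\pi$. Lemma \ref{measure}, applied to $\pi_*\mu$, bounds the measure of the points of the first kind. The identity component is an invariant torus of smaller dimension, and the induction hypothesis applies to the restriction of $\mu$ to it. This proves (i).

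We record two facts for later use. First,
\begin{equation}\label{atoms}
\parbox{0.82\textwidth}{if $\mu_k$ are invariant probability measures with $\sup_x\mu_k\{x\}\to0$, then every weak limit $\mu$ has no atoms.}
\end{equation}
Indeed, apply (i) to the image of $\mu_k\times\mu_k$ under $(x,y)\mapsto x-y$. This gives
\[
(\mu_k\times\mu_k)\{\dist(x,y)<\delta\}\le\varepsilon+\sup_x\mu_k\{x\}.
\]
The set on the left is open, so $\mu\times\mu$ gives the diagonal mass at most $\varepsilon$, for every $\varepsilon$.

Second, for each $m$ the points whose orbit has at most $m$ elements form a finite set of torsion points. This holds because $\Gamma$, being finitely generated, has only finitely many subgroups of index at most $m$, and by (H) each of them fixes only a finite subgroup of $\TT^N$.

(ii) We claim that there are $c_1>0$ and an integer $q\ge1$ such that $\nu(V)\ge c_1$ for every ergodic probability measure $\nu$ that is not carried by the $q$-torsion subgroup $\TT^N[q]$. Otherwise there are ergodic measures $\nu_k$, not carried by $\TT^N[k!]$, with $\nu_k(V)\to0$. Each $\nu_k$ has no atoms or is uniform on a finite orbit, and the sizes of these orbits tend to infinity. By \eqref{atoms}, a weak limit has no atoms. Its support is then an infinite closed invariant set that misses $V$, contrary to Proposition \ref{berend}.

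In the present case $\pi$ has finite kernel, and $A_1,\dots,A_r$ act on $X$ as independent units. Let $x$ be a non-torsion point, so that $\pi(qx)\ne0$. Let $\mu$ be any weak limit, as $L\to\infty$, of the averages of the point masses at $A_1^{a_1}\cdots A_r^{a_r}x$ over $a\in B_L\cap\ZZ^r$. This measure is invariant. By Lemma \ref{point},
\[
\mu(\TT^N[q])\le\mu\{y:\|\pi(qy)\|<\delta_0\}\le1-c_0.
\]
The ergodic decomposition now gives $\mu(V)\ge c_0c_1$. Since $V$ is open, (ii) follows with $c(V)=c_0c_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{periodic}]
Suppose that a limit $\mu$ gives positive mass to a translate $z+Y$ of a proper subtorus, and take $\dim Y$ minimal. The distinct sets $\gamma(z+Y)$ have equal mass, and their pairwise intersections are null by minimality. So there are only finitely many of them, and $Y$ is invariant under a subgroup $\Gamma'$ of finite index.

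For fixed $m\ge1$ and $\gamma\in\Gamma$, the set $\{x:m\gamma x\in Y\}$ is a proper closed subgroup that depends only on the coset $\gamma\Gamma'$. Hence the orders of the images of the points of $\Gamma x_k$ in $\TT^N/Y$ tend to infinity uniformly. So do the sizes of their $\Gamma'$-orbits. By \eqref{atoms}, applied to $\Gamma'$ on $\TT^N/Y$, the image of $\mu$ has no atoms. This contradicts $\mu(z+Y)>0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gap}]
Let $R$ be the additive group generated by $\Oc_K^*$. Its dual is a torus, and the action of $\Oc_K^*$ on it satisfies (H) by the unit theorem. Let $\mu$ be the uniform measure on the orbit of $\psi|_R$, and let $\nu$ be the image of $\mu\times\mu$ under the difference map. The Fourier coefficient of $\nu$ at every unit equals
\[
\Bigl|\frac1{\#G}\sum_{u\in G}\psi(u)\Bigr|^2.
\]
Suppose that this number tends to $1$ along a sequence of pairs $(\mathfrak a,\psi)$. Since the units generate $R$, the measures $\nu$ converge to the point mass at $0$. Theorem \ref{main}(i) then gives $\nu\{0\}>1/2$ from some point on. But $\nu\{0\}$ is the reciprocal of the size of the orbit. So $\psi|_R$ is a fixed point, and $\psi$ is constant on $G$, contrary to the assumption.
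\end{proof}

\end{document}
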